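\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{parskip}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Dom}{Dom}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A short proof that trivial Diederich--Forn\ae ss index implies regularity in the $\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that the $\dbar$-Neumann operators of a smooth bounded pseudoconvex domain of Diederich--Forn\ae ss index one preserve the Sobolev spaces $W^k$. It needs no assumption on the weakly pseudoconvex points and no maximal estimates.
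\end{abstract}

\section{Introduction}

Much of several complex variables rests on solving the equation $\dbar u=f$ with estimates. H\"ormander \cite{Ho65} solved it in $L^2$ on every bounded pseudoconvex domain $\Omega\subset\C^n$. His estimate also shows that $\Box=\dbar\dbar^*+\dbar^*\dbar$ has a bounded inverse $N_q$ on $(0,q)$-forms, $1\le q\le n$. This inverse is the $\dbar$-Neumann operator. It is closely tied to the Bergman projection $P_q$, the orthogonal projection onto the $\dbar$-closed $(0,q)$-forms.

The boundary conditions attached to $\Box$ are not coercive, so the Sobolev regularity of $N_q$ depends on the geometry of the boundary. Kohn \cite{Ko63} proved regularity on strongly pseudoconvex domains, and Catlin \cite{Ca87} on domains of finite type. Boas--Straube \cite{BS91} proved it when some defining function is plurisubharmonic on the boundary. On the worm domains it fails, by the work of Barrett \cite{Ba92} and Christ \cite{Ch96}.

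Diederich--Forn\ae ss \cite{DF77} showed that a smooth bounded pseudoconvex domain has a defining function $\rho$ for which $-(-\rho)^\eta$ is plurisubharmonic for some $\eta\in(0,1]$. The supremum of these exponents, over all smooth defining functions, is the \emph{Diederich--Forn\ae ss index}. The index is called \emph{trivial} when it equals $1$. We shall use plurisubharmonicity only near the boundary.

Kohn \cite{Ko99}, Harrington \cite{Ha11} and Pinton--Zampieri \cite{PZ14} derived regularity from trivial index together with some control of the defining functions as $\eta\to1$. Without such control, Berndtsson--Charpentier \cite{BC00} obtained Sobolev estimates of order less than half the index. Liu \cite[Theorem 1.1]{Li22} obtained estimates of all orders from trivial index under two further hypotheses: the domain satisfies maximal estimates, and its weakly pseudoconvex points lie in a submanifold of the boundary perpendicular to $L_n-\overline{L}_n$, where $L_n$ is the complex normal. Liu--Straube \cite{LS22} removed the second hypothesis and adapted the first to the degree of the forms. That the first can be removed as well is recorded as a conjecture in \cite{St25} and \cite{GS25}.

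We give a simpler proof of the theorem of Liu. It uses neither hypothesis, so it also proves the conjecture.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with smooth boundary and trivial Diederich--Forn\ae ss index. Then for every integer $k\ge0$ the operators $N_q$, $1\le q\le n$, and $P_q$, $0\le q\le n$, map $W^k_{(0,q)}(\Omega)$ continuously to itself.
\end{theorem}

The Sobolev embedding theorem gives the following consequence.

\begin{corollary}
A domain as in Theorem \ref{main} has globally regular $\dbar$-Neumann operators and satisfies condition R.
\end{corollary}

The simplification comes from one choice. Trivial index provides a function $\phi$ whose complex Hessian dominates $\beta=\partial\phi-\omega$, where $\omega$ is a D'Angelo form. The Morrey--Kohn--H\"ormander inequality then controls contractions $\beta\ip w$, but not products $\bar\beta\wedge w$. Earlier proofs meet such products and use maximal estimates to handle them. We write $f-P_qf=\dbar^*v$, and instead of the canonical solution we take the one with
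\[
\dbar(e^\psi v)=0,\qquad \psi=2k\phi+t|z|^2 .
\]
The only dangerous product is then the one that the weighted inequality already contains. The proof reduces to one application of that inequality and one integration by parts. We do not need the integrated estimate for D'Angelo forms that is the core of \cite{LS22}. Nor do we need subelliptic multipliers, pseudolocal estimates, boundary charts, or an exact formula for commutators with $\dbar^*$.

The ingredients have the following sources. Lemma \ref{weight} is a form of an inequality of Liu \cite{Li19} and Yum \cite{Yu21}, as used in \cite{LS22}. Lemma \ref{benign} is due to Boas--Straube \cite{BS91}. We prove both. The pairing in Section \ref{comm} and the exhaustion by strongly pseudoconvex domains follow the vector field method of \cite{BS91}. The weight $e^{2k\phi}$ plays the role of the rescaled vector fields in \cite{HL20,Li22,LS22}, and the term $t|z|^2$ comes from Kohn \cite{Ko73}. Multiplying a minimal solution by $e^\psi$, so that it becomes minimal for the weight $e^{-\psi}$, is the device of Berndtsson--Charpentier \cite{BC00}. What we add is its use on derivatives of order $k$, with $t$ fixed before $\phi$.

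Section \ref{prelim} states the three classical theorems that we quote; none of them involves the index. Sections \ref{index}--\ref{comm} contain the estimates, and Section \ref{proof} combines them.

\section{Preliminary}\label{prelim}

Smooth means $C^\infty$. We write $\partial_j=\partial/\partial z_j$ and $\partial_{\bar j}=\partial/\partial\bar z_j$, and subscripts on $r$ and $h$ denote these derivatives. For a real function $h$ and $\xi,\zeta\in\C^n$, regarded as $(1,0)$ vectors, put
\[
H_h(\xi,\zeta)=\sum_{j,l}h_{j\bar l}\,\xi_j\bar\zeta_l,\qquad H_h(\xi)=H_h(\xi,\xi).
\]
Vector fields act on the Euclidean coefficients of forms. For a $(0,p)$-form $w$ and an increasing $(p-1)$-tuple $J$, let $w^J$ be the vector $(w_{jJ})_{j=1}^n$. Then $\sum_J'|w^J|^2=p|w|^2$. For a $(1,0)$-form $\beta$, the contraction
\[
\beta\ip w={\sum_J}'\beta(w^J)\,d\bar z_J
\]
is the pointwise adjoint of $\bar\beta\wedge{}$. Let $\vartheta$ be the formal adjoint of $\dbar$. Both $\beta\ip{}$ and $\vartheta$ are zero on functions.

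Let $D=\{r<0\}$ be a smooth bounded domain. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(D)$, and $\|\cdot\|_k$ for the norm of $W^k(D)$. Let $\mathcal D$ be the space of forms $w$, smooth on $\overline D$, with $\partial r\ip w=0$ on the boundary $bD$. These are the smooth forms in $\Dom(\dbar^*)$, and $\dbar^*=\vartheta$ on them.

\begin{theorem}[Morrey--Kohn--H\"ormander; see \cite{Ho65}, {\cite[Chapter 2]{St10}}]\label{MKH}
Let $D$ be pseudoconvex, let $\psi\in C^\infty(\overline D)$ be real, and let $w\in\mathcal D$. Then
\begin{align}
\sum_j\|\partial_{\bar j}w\|^2&\le\|\dbar w\|^2+\|\vartheta w\|^2,\label{mk}\\
\int_D{\sum_J}'H_\psi(w^J)\,e^\psi&\le\int_D\big(|\dbar w+\dbar\psi\wedge w|^2+|\vartheta w|^2\big)e^\psi.\label{mkh}
\end{align}
Moreover, every $\dbar$-closed $V\in L^2_{(0,p)}(D)$, $p\ge1$, equals $\dbar h$ for some $h$ with $\|h\|\le C\|V\|$, where $C$ depends only on the diameter of $D$.
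\end{theorem}

Inequality \eqref{mkh} is the usual one for the weight $e^{-\psi}$, applied to $e^\psi w$. It requires no sign condition on $H_\psi$.

\begin{theorem}[Kohn \cite{Ko63}, Kohn--Nirenberg \cite{KN65}]\label{kohn}
Let $D$ be strongly pseudoconvex and let $\psi\in C^\infty(\overline D)$ be real. Then the $\dbar$-Neumann operators $N^\psi$ of $L^2(D,e^{-\psi})$ preserve smoothness up to the boundary.
\end{theorem}

The weight changes $\dbar^*$ into $\dbar^*_\psi=e^\psi\dbar^*e^{-\psi}$, which differs from it by a term of order zero, so the subelliptic estimate is unaffected. We use this theorem only qualitatively. Recall also that $\dbar N^\psi\dbar=0$, and that $\dbar^*_\psi N^\psi\dbar$ is the orthogonal projection of $L^2(D,e^{-\psi})$ onto $(\ker\dbar)^\perp$.

\begin{theorem}[Boas--Straube \cite{BS90}]\label{equiv}
On a smooth bounded pseudoconvex domain, $N_q$ is continuous on $W^k$ if and only if $P_{q-1}$, $P_q$ and $P_{q+1}$ are. Here $1\le q\le n$ and $P_{n+1}=0$.
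\end{theorem}

Now fix a smooth defining function $r$ of $\Omega$. Fix also a real cutoff $\chi$ that equals $1$ near $b\Omega$ and is supported where $\partial r\neq0$. Put
\begin{equation}\label{fields}
X=\sum_jX_j\partial_j=\frac{\chi}{\sum_l|r_l|^2}\sum_jr_{\bar j}\,\partial_j,\qquad T=X-\overline X,\qquad \omega(\xi)=H_r(\xi,X).
\end{equation}
Then $Tr=0$ everywhere, and $\partial r(T)=Xr=1$ near $b\Omega$. On complex tangent vectors the $(1,0)$-form $\omega$ is the D'Angelo form of $r$.

We shall prove uniform estimates on the domains
\[
\Omega_\delta=\{r_\delta<0\},\qquad r_\delta=r+\delta e^{K|z|^2},
\]
which increase to $\Omega$ as $\delta\downarrow0$. If $K$ is large, they are strongly pseudoconvex for all small $\delta>0$. Indeed, pseudoconvexity of $\Omega$ gives $H_r(\xi)\ge-C(|r|+|\partial r(\xi)|)$ for unit vectors $\xi$ at points near $b\Omega$. Let $\xi$ be a unit complex tangent vector to $b\Omega_\delta$ at $z$, and put $m=K|\sum\bar z_j\xi_j|$. Then $|r|=\delta e^{K|z|^2}$ and $|\partial r(\xi)|=m|r|$, so
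\[
H_{r_\delta}(\xi)\ge|r|\,(K+m^2-C-Cm).
\]
This is positive if $K>C+C^2/4$. We fix such a $K$.

\section{The Diederich--Forn\ae ss index}\label{index}

The hypothesis on the index enters only through the following lemma.

\begin{lemma}\label{weight}
Let $\Omega$ have trivial index. There is a constant $C_0$ with the following property. For every $\epsilon>0$ there are a real $\phi\in C^\infty(\overline\Omega)$ and a constant $M>0$ such that
\begin{equation}\label{key}
\frac1\epsilon\,|\partial\phi(\xi)-\omega(\xi)|^2<H_\phi(\xi)+(C_0+Mr^2)|\xi|^2
\end{equation}
at every point of $\overline\Omega$, for all $\xi\in\C^n\setminus\{0\}$.
\end{lemma}

\begin{proof}
Choose a defining function $\rho=e^{-\phi_0}r$, with $\phi_0\in C^\infty(\overline\Omega)$, such that $-(-\rho)^\eta$ is plurisubharmonic near $b\Omega$ for some $\eta\ge1/(1+\epsilon)$. Put $\Phi=-\log(-\rho)=\phi_0-\log(-r)$. Plurisubharmonicity of $-e^{-\eta\Phi}$ gives
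\begin{equation}\label{df}
H_\Phi(\xi)\ge\frac{1}{1+\epsilon}\,|\partial\Phi(\xi)|^2 .
\end{equation}
Let $p\in b\Omega$, let $L\in\C^n$ satisfy $\partial r(L)=H_r(L)=0$ at $p$, and let $c\in\C$. At a point $z$ on the inner normal at $p$, put
\[
\tau=-r(z),\qquad L_z=L-\partial r(L)X,\qquad \xi=L_z+c\tau X .
\]
Then $\partial r(\xi)=c\tau$. Hence $\partial\Phi(\xi)=\partial\phi_0(\xi)+c$ and
\[
H_\Phi(\xi)=H_{\phi_0}(\xi)+\frac{H_r(L_z)}{\tau}+2\Re\big(\bar c\,\omega(L_z)\big)+|c|^2\tau H_r(X)+|c|^2 .
\]
The function $H_r(L_z)$ is smooth in $z$ and vanishes at $p$. So $H_r(L_z)\le C\tau|L|^2$, with $C$ depending only on $r$. Let $z\to p$ in \eqref{df} and complete the square:
\[
H_{\phi_0}(L)+C|L|^2+|c+\omega(L)|^2\ge\frac1{1+\epsilon}\,|\partial\phi_0(L)+c|^2 .
\]
With $a=\partial\phi_0(L)-\omega(L)$ and $c=a/\epsilon-\omega(L)$, this becomes
\[
H_{\phi_0}(L)+C|L|^2\ge|a|^2/\epsilon .
\]
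Put $C_0=C+1$ and $F_\phi(\xi)=H_\phi(\xi)+C_0|\xi|^2-\epsilon^{-1}|\partial\phi(\xi)-\omega(\xi)|^2$. We have shown that $F_{\phi_0}>0$ on the unit Levi null vectors.

If $F$ and $G\ge0$ are continuous on a compact set and $F>0$ where $G=0$, then $F+MG>0$ for large $M$. We use this three times, always on unit vectors. First, on complex tangent vectors to $b\Omega$, the function $\phi_1=\phi_0+M_1r$ satisfies
\[
F_{\phi_1}=F_{\phi_0}+M_1H_r>0
\]
for large $M_1$. Next, on all vectors at points of $b\Omega$, the function $\phi=\phi_1+M_2r^2$ satisfies
\[
F_\phi(\xi)=F_{\phi_1}(\xi)+2M_2|\partial r(\xi)|^2>0
\]
for large $M_2$. Finally, $F_\phi+Mr^2>0$ at all points of $\overline\Omega$ for large $M$.
\end{proof}

Since \eqref{key} is a strict inequality on a compact set of unit vectors, it persists for small $\delta$ when $r$ is replaced by $r_\delta$, both in \eqref{key} and in the definition of $\omega$. The same $\phi$, $C_0$ and $M$ serve for all these $\delta$.

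\section{The properties of benign derivatives}\label{ben}

In Sections \ref{ben}--\ref{comm} we work on $D=\Omega_\delta$ for small $\delta>0$. We write $r$ for $r_\delta$ and define $X$, $T$, $\omega$ from it by \eqref{fields}. All derivatives of their coefficients are bounded uniformly in $\delta$, and the same is true of every operator constructed from them below. The constants in $\lesssim$ and $O(\cdot)$ are independent of $\delta$ and of the forms being estimated. They may depend on everything else, including $k$ and the weights.

Call a smooth complex vector field $Z$ \emph{tangential} if $Zr=0$ on $bD$. Call it \emph{benign} if $\partial r(Z)=0$ on $bD$, that is, if its $(1,0)$ part is tangential. The fields $\partial_{\bar j}$, $\partial_j-r_jT$ and $rT$ are benign.

Tangential fields need not preserve $\mathcal D$, but this is easily corrected. If $A$ is a product of $m$ tangential fields, put
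\[
A^\sharp w=Aw+\Big(\sum_jX_j\,d\bar z_j\Big)\wedge\big(A(\partial r\ip w)-\partial r\ip Aw\big).
\]
Then $A^\sharp-A$ has order at most $m-1$, and $A^\sharp$ preserves $\mathcal D$. Indeed, if $w\in\mathcal D$, the last factor equals $-\partial r\ip Aw$ on $bD$. It is therefore annihilated by $\partial r\ip{}$ there, and $Xr=1$ gives $\partial r\ip A^\sharp w=0$.

The next lemma is from \cite{BS91}; see also \cite[Lemma 5.6]{St10}. We include the proof, which shows that the constant is uniform in $\delta$.

\begin{lemma}\label{benign}
Let $k\ge1$ and let $Z$ be benign, with all derivatives of its coefficients bounded uniformly in $\delta$. Then for $w\in\mathcal D$,
\[
\|Zw\|_{k-1}^2\lesssim\|\dbar w\|_{k-1}^2+\|\vartheta w\|_{k-1}^2+\|w\|_{k-1}\|w\|_k .
\]
\end{lemma}

\begin{proof}
The fields $T$, $Y_j=\partial_j-r_jX$ and $\overline Y_j$ are tangential. Modulo them, $\partial_j\equiv r_j\overline X$ and $\partial_{\bar j}\equiv r_{\bar j}\overline X$. So for any smooth form $h$, modulo these tangential derivatives of $h$,
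\[
\partial r\ip\dbar h-\dbar r\wedge\vartheta h\equiv\partial r\ip(\dbar r\wedge\overline Xh)+\dbar r\wedge(\partial r\ip\overline Xh)=\Big(\sum_l|r_l|^2\Big)\overline Xh .
\]
Thus every first derivative of $h$ is a combination of $Th$, $Y_jh$, $\overline Y_jh$, $\dbar h$ and $\vartheta h$. Induction on $m$ gives
\begin{equation}\label{nonchar}
\|h\|_m\lesssim\sum_A\|Ah\|+\|\dbar h\|_{m-1}+\|\vartheta h\|_{m-1}.
\end{equation}
Here $A$ runs over the products of at most $m$ of these fields, and the last two terms are absent for $m=0$.

Take $m=k-1$. Applying \eqref{mk} to $A^\sharp w$ and commuting, we get
\[
\|A\partial_{\bar j}w\|\lesssim\|\dbar w\|_{k-1}+\|\vartheta w\|_{k-1}+\|w\|_{k-1}.
\]
Since $\partial_{\bar j}$ commutes with $\dbar$ and $\vartheta$, inequality \eqref{nonchar} with $h=\partial_{\bar j}w$ gives the same bound for $\|\partial_{\bar j}w\|_{k-1}$. This proves the lemma for fields of type $(0,1)$.

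If $Y$ is tangential of type $(1,0)$, two integrations by parts give $\|Yh\|^2=\|\overline Yh\|^2+O(\|h\|\,\|h\|_1)$ for smooth $h$. Apply this to the derivatives of $w$ of order at most $k-1$, and use the case just proved.
\end{proof}

\section{Estimates for the equation \texorpdfstring{$\dbar^*v=u$}{dbar* v = u}}\label{est}

Fix $k\ge1$ and $0\le q\le n-1$. Let $\epsilon>0$ and $t>0$, take $\phi$ from Lemma \ref{weight}, and let $\delta$ be so small that \eqref{key} holds on $D$. Put
\[
\beta=\partial\phi-\omega,\qquad \lambda=e^{2k\phi},\qquad \psi=2k\phi+t|z|^2,
\]
and write $(a,b)_\lambda=(\lambda a,b)$ and $\|a\|_\lambda^2=(a,a)_\lambda$.

Let $f$ be a $(0,q)$-form smooth on $\overline D$, let $g$ be its Bergman projection on $D$, and put $u=f-g$. By Theorem \ref{kohn} with the trivial weight, $u$ and $g$ are smooth on $\overline D$. Since $u\perp\ker\dbar$, we have $u\in\mathcal D$ and $\vartheta u=0$. Also $\dbar u=\dbar f$.

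The form $e^\psi u$ is orthogonal to $\ker\dbar$ in $L^2(D,e^{-\psi})$. Hence the smooth form $V=N^\psi\dbar(e^\psi u)$ satisfies $\dbar V=0$ and $\dbar_\psi^*V=e^\psi u$. For $v=e^{-\psi}V$ this says
\begin{equation}\label{v}
v\in\mathcal D,\qquad \vartheta v=u,\qquad \dbar v+\dbar\psi\wedge v=0 .
\end{equation}
Write $V=\dbar h$ as in Theorem \ref{MKH}. Then $\|v\|^2\lesssim(v,V)=(u,h)\lesssim\|u\|\,\|v\|$, so
\begin{equation}\label{L2}
\|v\|\lesssim\|u\|\le\|f\| .
\end{equation}

To keep track of errors, put
\[
S=\|f\|_k+\|u\|_k+\|v\|_k,\qquad s=\|f\|_k+\|u\|_{k-1}+\|v\|_{k-1},\qquad E=\sqrt{Ss}.
\]
Thus $s\le E\le S$. For forms, $a=b+O(E)$ means $\|a-b\|\lesssim E$. Lemma \ref{benign}, applied to $u$ and $v$, shows that
\begin{equation}\label{small}
\|Zu\|_{k-1}+\|Zv\|_{k-1}+\|Zg\|_{k-1}\lesssim E\qquad\text{for benign }Z .
\end{equation}
Let $B$ be a differential operator of order at most $k$ with matrix coefficients. Substitute $\partial_j=r_jT+(\partial_j-r_jT)$ in its terms of order $k$, and commute the benign fields to the right. By \eqref{small},
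\begin{equation}\label{reduce}
Bu=b\,T^ku+O(E),\qquad Bv=b\,T^kv+O(E),
\end{equation}
where the matrix function $b$ is determined by $\partial r$ and the top coefficients of $B$. In particular,
\begin{equation}\label{onlyT}
S\lesssim\|T^ku\|+\|T^kv\|+E .
\end{equation}

\begin{proposition}\label{first}
There are constants $t>0$ and $\Lambda>0$, independent of $\epsilon$, $\phi$, $\delta$ and $f$, such that for this value of $t$,
\[
\frac{2k}{\epsilon}\,\|\beta\ip T^kv\|_\lambda^2+\|T^kv\|_\lambda^2\le\Lambda\|T^ku\|_\lambda^2+O(SE).
\]
\end{proposition}

\begin{proof}
Put $w=(T^k)^\sharp v$. Then $w\in\mathcal D$ and $w=T^kv+O(s)$. The operators
\[
B'=\vartheta(T^k)^\sharp-T^k\vartheta,\qquad B''=\dbar(T^k)^\sharp-T^k\dbar
\]
have order at most $k$ and do not involve $\phi$ or $t$. Let $b'$ and $b''$ be the corresponding matrices in \eqref{reduce}. Their operator norms satisfy $2|b'|^2+|b''|^2\le C_1$, with $C_1$ independent of $\epsilon$, $\phi$, $t$ and $\delta$. We choose
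\[
t=2kC_0+C_1+1,\qquad \Lambda=2\max_{\overline\Omega}e^{t|z|^2}.
\]

By \eqref{v}, $T^k\dbar v=-T^k(\dbar\psi\wedge v)=-\dbar\psi\wedge w+O(s)$. Therefore
\[
\vartheta w=T^ku+b'\,T^kv+O(E),\qquad \dbar w+\dbar\psi\wedge w=b''\,T^kv+O(E).
\]
So the right side of \eqref{mkh} is at most
\[
\int_D\big(2|T^ku|^2+C_1|T^kv|^2\big)e^\psi+O(SE).
\]
For the left side, we apply \eqref{key} to each vector $w^J$ and obtain
\[
{\sum_J}'H_\psi(w^J)\ge\frac{2k}\epsilon|\beta\ip w|^2+(C_1+1)|w|^2-2kM(q+1)|rw|^2 .
\]
Since $Tr=0$ and $rT$ is benign, $rw=T^{k-1}(rT)v+O(s)=O(E)$. Replacing $w$ by $T^kv$ in the other two terms changes their integrals by $O(Ss)$. Thus \eqref{mkh} yields
\[
\int_D\Big(\frac{2k}\epsilon|\beta\ip T^kv|^2+|T^kv|^2\Big)e^\psi\le2\int_D|T^ku|^2e^\psi+O(SE).
\]
The proposition follows because $\lambda\le e^\psi\le\Lambda\lambda/2$.
\end{proof}

\section{Commutators}\label{comm}

Only one commutator has to be computed. Write $\omega=\sum\omega_l\,dz_l$. Near $bD$ we have $\sum r_jX_j=1$, so
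\[
\partial r\big([\partial_{\bar l},T]\big)=\sum_jr_j\,\partial_{\bar l}X_j=-\sum_jr_{j\bar l}X_j=-\overline{\omega_l}.
\]
Hence the fields $Z_l=[\partial_{\bar l},T]+\overline{\omega_l}\,T$ are benign, and
\begin{equation}\label{commutator}
[\dbar,T]=-\bar\omega\wedge T+\sum_ld\bar z_l\wedge Z_l .
\end{equation}

\begin{proposition}\label{second}
With the notation of Section \ref{est},
\[
\|T^ku\|_\lambda^2\le4k^2\|\beta\ip T^kv\|_\lambda^2+O(SE).
\]
\end{proposition}

\begin{proof}
Since $u=\dbar^*v$, we have $(\lambda T^{2k}g,u)=(\dbar(\lambda T^{2k}g),v)$. That is,
\begin{equation}\label{pair}
(T^{2k}g,u)_\lambda=2k\,(T^{2k}g,\partial\phi\ip v)_\lambda+(\dbar T^{2k}g,v)_\lambda .
\end{equation}
The field $T$ is tangential and $\overline T=-T$. So it is symmetric for $(\cdot,\cdot)_\lambda$ up to a term of order zero, with no boundary terms. Moving $k$ factors $T$ to the right gives
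\begin{align*}
(T^{2k}g,u)_\lambda&=(T^kg,T^ku)_\lambda+O(Ss),\\
(T^{2k}g,\partial\phi\ip v)_\lambda&=(T^kg,\partial\phi\ip T^kv)_\lambda+O(Ss).
\end{align*}

For the last term of \eqref{pair}, put $B_0=\dbar$ and $B_{j+1}=[B_j,T]$. These operators have order at most one. Since $B_0g=0$,
\[
\dbar T^{2k}g=\sum_{j=1}^{2k}\binom{2k}{j}T^{2k-j}B_jg .
\]
If $j\ge2$, we move $\min(2k-j,k-1)$ factors $T$ onto $v$. At most $k$ derivatives remain on $g$, so the term contributes $O(\|g\|_k\|v\|_{k-1})=O(Ss)$. If $j=1$, we move $k$ factors. By \eqref{commutator} and \eqref{small}, $T^{k-1}B_1g=-\bar\omega\wedge T^kg+O(E)$. Therefore
\[
(\dbar T^{2k}g,v)_\lambda=-2k\,(T^kg,\omega\ip T^kv)_\lambda+O(SE).
\]

Insert these three formulas in \eqref{pair}, and use $T^kg=T^kf-T^ku=-T^ku+O(s)$. The result is
\[
\|T^ku\|_\lambda^2=2k\,(T^ku,\beta\ip T^kv)_\lambda+O(SE).
\]
The first term on the right has modulus at most $\frac12\|T^ku\|_\lambda^2+2k^2\|\beta\ip T^kv\|_\lambda^2$, which proves the proposition.
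\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

The cases $k=0$ and $P_n=I$ are clear, so let $k\ge1$ and $0\le q\le n-1$. First take $t$ and $\Lambda$ from Proposition \ref{first}. Then put $\epsilon=1/(4k\Lambda)$ and take $\phi$ from Lemma \ref{weight}. This order of choices is possible because $t$ and $\Lambda$ do not depend on $\phi$. From now on the weights are fixed.

For all small $\delta>0$, Propositions \ref{first} and \ref{second} give
\[
\|T^ku\|_\lambda^2\le2k\epsilon\Lambda\|T^ku\|_\lambda^2+O(SE)=\tfrac12\|T^ku\|_\lambda^2+O(SE).
\]
All the norms are finite, since $u$ and $v$ are smooth on $\overline{\Omega}_\delta$. Hence $\|T^ku\|^2\lesssim SE$, and Proposition \ref{first} then gives $\|T^kv\|^2\lesssim SE$. By \eqref{onlyT}, $S^2\lesssim SE$. Since $E=\sqrt{Ss}$, this means $S\lesssim s$, so
\[
\|u\|_k+\|v\|_k\lesssim\|f\|_k+\|u\|_{k-1}+\|v\|_{k-1}.
\]
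For every $\kappa>0$ we have $\|h\|_{k-1}\le\kappa\|h\|_k+C_\kappa\|h\|$. The constant $C_\kappa$ is uniform in $\delta$, because $\overline\Omega_\delta$ is the image of $\overline\Omega$ under diffeomorphisms that tend smoothly to the identity. Taking $\kappa$ small and using \eqref{L2}, we obtain $\|u\|_k\lesssim\|f\|_k$. Thus the Bergman projection $P_q^\delta$ of $\Omega_\delta$ satisfies
\begin{equation}\label{uniform}
\|P_q^\delta f\|_{W^k(\Omega_\delta)}\le C\|f\|_{W^k(\Omega)},\qquad f\in C^\infty_{(0,q)}(\overline\Omega),
\end{equation}
with $C$ independent of $f$ and of small $\delta>0$.

It remains to let $\delta\to0$. Extend $P_q^\delta f$ by zero to $\Omega$. These forms are bounded in $L^2(\Omega)$, so along some sequence $\delta\to0$ they converge weakly to a form $g_0$. Every compact subset of $\Omega$ eventually lies in $\Omega_\delta$, so $\dbar g_0=0$. For each $\dbar$-closed $h\in L^2_{(0,q)}(\Omega)$,
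\[
(f-g_0,h)_{L^2(\Omega)}=\lim\,(f-P_q^\delta f,h)_{L^2(\Omega_\delta)}=0 .
\]
Hence $g_0=P_qf$. By \eqref{uniform} and weak lower semicontinuity, $\|P_qf\|_{W^k(\Omega')}\le C\|f\|_{W^k(\Omega)}$ for every open $\Omega'\Subset\Omega$, and therefore also for $\Omega'=\Omega$. Since $C^\infty_{(0,q)}(\overline\Omega)$ is dense in $W^k_{(0,q)}(\Omega)$, the projection $P_q$ is continuous on $W^k$.

This holds for every $q$, so Theorem \ref{equiv} shows that $N_q$ is continuous on $W^k$ for $1\le q\le n$. \qed

\end{document}
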